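\documentclass{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Ball}{\mathcal{B}}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\newtheorem{theorem}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Liouville graphs quasi-isometric to non-amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that mapping class groups of closed surfaces of genus at least three are quasi-isometric to bounded degree graphs on which every bounded harmonic function is constant. The same holds for a product of two regular trees, and for $\Out(F_n)$ and $\SL_n(\Z)$ when $n\ge5$. We also construct tame Markov chains on mapping class groups that remain tight in the curve graph, so the linear progress theorem of Goldsborough and Sisto does not extend to all acylindrically hyperbolic groups. In contrast, a non-amenable group with a superlinear-divergent quasi-geodesic is never quasi-isometric to a Liouville graph of bounded degree.
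\end{abstract}

\maketitle

\section{Introduction}

By Liouville's theorem, a bounded harmonic function on Euclidean space is constant. A connected graph is called \emph{Liouville} if the same is true for its simple random walk $(Z_n)$, that is, if every bounded solution of
\[
u(x)=\E_x[u(Z_1)]
\]
is constant. Going back to Furstenberg, it is known that a Cayley graph of a non-amenable group is never Liouville (see \cite{KV}). Non-amenability is invariant under quasi-isometries of bounded degree graphs. The Liouville property is not, by examples of Lyons \cite{Lyons} and Benjamini \cite{Benjamini}, and there are non-amenable Liouville graphs, such as a binary tree with an expander placed on each level \cite{BK}. This leaves the question of whether the large-scale geometry of a non-amenable \emph{group} already forces non-constant bounded harmonic functions to exist. For hyperbolic groups it does, by work of Ancona \cite{Ancona}.

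For many other groups, bounded harmonic functions come from an action on a hyperbolic space $X$. Random walks on mapping class groups converge to filling laminations \cite{KM} and make linear progress in the curve graph \cite{Maher}. Convergence and linear progress hold for all non-elementary actions (\cite{MT}, \cite{BMSS}, \cite{Gouezel}). To make this theory compatible with quasi-isometries, Goldsborough and Sisto \cite{GS} introduced \emph{tame} Markov chains. These have bounded jumps, satisfy $\Prob_x(Z_n=y)\le C\rho^n$ for some $\rho<1$, and are uniformly irreducible, but they need not be invariant under the group. Goldsborough and Sisto proved that tame chains make linear progress in $X$ for several classes of acylindrically hyperbolic groups, including relatively hyperbolic groups, 3-manifold groups, and groups with a superlinear-divergent loxodromic WPD element. The general case, and in particular that of mapping class groups, was left open. For mapping class groups, linear progress was later obtained under the further assumption that the chain is quasi-homogeneous \cite{GHPS}.

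Our purpose is to answer both questions in the negative. Let $G$ be a group with a fixed finite generating set. A \emph{model} of $G$ is a bounded degree graph obtained from the Cayley graph by adding edges whose endpoints are a uniformly bounded distance apart. Thus a model is bi-Lipschitz equivalent to $G$, and if $G$ is non-amenable then its simple random walk is a tame Markov chain. We allow loops and multiple edges. They can be removed by subdivision, which affects neither the quasi-isometry type nor the Liouville property.

\begin{theorem}\label{thm:main}
Each of the following groups has a Liouville model: the mapping class group $\Mod(\Sigma_g)$ of a closed surface of genus $g\ge3$; the groups $\Out(F_n)$ and $\SL_n(\Z)$ for $n\ge5$; and $F_4\times F_4$.
\end{theorem}

As far as we know, these are the first non-amenable Cayley graphs shown to be quasi-isometric to Liouville graphs of bounded degree. The general statement is Theorem \ref{thm:general}. It rests on the following structure. A \emph{chain} in $G$ is a family $B_0,\ldots,B_k$ of free subgroups of rank two such that
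\begin{enumerate}
\item the graph on $\{0,\ldots,k\}$ that joins $i$ to $j$ when $B_i$ and $B_j$ commute is connected, and
\item the centralizers of $B_0,\ldots,B_k$ together generate $G$.
\end{enumerate}

\begin{theorem}\label{thm:trap}
Let $G$ be a finitely generated group with a chain $B_0,\ldots,B_k$. Then $G$ has a model whose simple random walk $(Z_n)$, started at $id$, almost surely visits $B_0$ infinitely often. Moreover, for each acylindrical action of $G$ on a hyperbolic space $X$ and each $o\in X$, there exists $C>0$ such that
\[
\Prob\big(d_X(o,Z_no)\ge R\big)\le Ce^{-R/C}\qquad\text{for all } n,R\ge0.
\]
\end{theorem}

All the groups in Theorem \ref{thm:main} have chains. In particular, Theorem \ref{thm:trap} applies to the action of $\Mod(\Sigma_g)$ on the curve graph, which is acylindrical \cite{Bowditch}. Hence quasi-homogeneity cannot be dropped in \cite{GHPS}, even for reversible chains. We make no claim about push-forwards of random walks from other groups, which are quasi-homogeneous.

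Our starting point is the method by which Chawla, Choi, He and Rafi \cite{CCHR}, building on \cite{GS} and \cite{Gouezel}, proved a central limit theorem for groups with a superlinear-divergent geodesic. It compares two time scales. A walk traces a prescribed segment of length $L$ by accident within time $e^{CL}$. On the other hand, an escaping path needs time $e^{L/\delta}$ to move back along that segment, and superlinear divergence allows $\delta$ to be arbitrarily small. Segments of logarithmic length are therefore created faster than they are undone. We first show that this comparison needs no invariance of the walk and yields bounded harmonic functions.

\begin{theorem}\label{thm:positive}
Let $G$ be a finitely generated non-amenable group with a superlinear-divergent quasi-geodesic $\gamma:\Z\to G$. Then no connected bounded degree graph quasi-isometric to $G$ is Liouville. Likewise, every tame Markov chain on $G$ has a non-constant bounded harmonic function.
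\end{theorem}

Theorems \ref{thm:main} and \ref{thm:trap} come from making the same comparison go the other way. In a group with a chain, both time scales are exponential in $L$, and their rates can be adjusted by changing the graph. Given a parameter $M$, we add edges so that each unit of $L$ costs a factor of about $3^{M}$ to create but only a factor of about $2M$ to undo. Chains of commuting subgroups are a familiar tool from the theories of cost \cite{Gaboriau} and thickness \cite{BDM}, and our recurrence estimates use Foster's drift method \cite{Foster}.

\subsection*{Outline of the paper}
Section \ref{sec:geometry} contains the geometry of superlinear-divergent lines and of chains. In Section \ref{sec:alignment}, we align one logarithmic segment at each scale and prove Theorem \ref{thm:positive}. In Section \ref{sec:trap}, we construct models that attract the walk to a subgroup and prove Theorem \ref{thm:trap}. In Section \ref{sec:erase}, the subgroup is a product of two free groups, and we let the walk erase its two coordinates in turn. This gives Liouville models. The hypotheses are checked for the groups of Theorem \ref{thm:main} in Appendix \ref{app:examples}.

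\section{Divergence and chains}\label{sec:geometry}

Throughout, $G$ is a group with a finite symmetric generating set $S$ and word metric $d$, and $\Ball(x,R)$ is the closed ball of radius $R$ about $x$.

\subsection{Superlinear-divergent lines}

\begin{definition}[\cite{GS}, {\cite[Definition 2.1]{CCHR}}]
A quasi-geodesic $\gamma:\Z\to G$ is \emph{superlinear-divergent} if there are a coarsely Lipschitz map $G\to\gamma$ that moves the points of $\gamma$ a bounded amount, a constant $\theta$, and a function $f$ with $f(R)/R\to\infty$, such that the following holds. Every path that avoids the $R$--neighborhood of $\gamma$, and whose endpoints have images more than $\theta$ apart, has length at least $f(R)$.
\end{definition}

Fix such a line with $\gamma(0)=id$. Choose $\pi(x)\in\Z$ so that $\gamma(\pi(x))$ is the image of $x$, and call $\hgt(x):=d(x,\gamma)$ the \emph{height} of $x$. There is an integer $A\ge1$ such that
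\begin{gather}
|\pi(x)-\pi(y)|\le A\,d(x,y),\qquad |\pi(\gamma(n))-n|\le A,\qquad d(\gamma(n),\gamma(n+1))\le A,\label{eq:lip}\\
d(x,y)\le A\big(\hgt(x)+\hgt(y)+|\pi(x)-\pi(y)|+1\big).\label{eq:box}
\end{gather}
After enlarging $\theta$, the definition gives the following.
\begin{enumerate}[label=(S)]
\item For each $\lambda$ and all sufficiently large $r$, the function $\pi$ changes by at most $\theta$ along any edge path of length at most $\lambda r$ whose vertices have height at least $r$.
\end{enumerate}
The same statements hold, with the same constants, for the lines $n\mapsto g\gamma(\pm n)$ with coordinates $x\mapsto\pm\pi(g^{-1}x)$.

The next lemma is a form of \cite[Lemma 2.6]{CCHR}. We reproduce the argument for completeness.

\begin{lem}\label{lem:landing}
For each $\delta>0$ there exists $K$ with the following property. Let $[x,y]$ be a geodesic whose vertices have height at most $D$, where $D\ge1$, and let $n\in\Z$ satisfy
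\[
\pi(x)\le n-\delta\log D-K\qquad\text{and}\qquad\pi(y)\ge n+\delta\log D+K.
\]
Then $[x,y]$ meets $\Ball(\gamma(n),K)$.
\end{lem}

\begin{proof}
Fix an integer $\lambda\ge4A$ with $\theta/\log\lambda\le\delta$. Let $z\in[x,y]$ have height $r\ge r_1$, where $r_1$ is large in terms of $\lambda$. Follow $[x,y]$ from $z$ in one direction, and stop when the height is at most $r/\lambda$ (a \emph{fall}), when it equals $\lambda r$ (a \emph{rise}), or else at the endpoint.

The segment traversed has length less than $3A\lambda r$. Otherwise (S) applies to its initial segment of that length, and \eqref{eq:box} gives $3A\lambda r\le A(2\lambda r+\theta+1)$, which is false for large $r$. By (S) again, $\pi$ changes by at most $\theta$ along the segment.

There cannot be a fall in both directions. Indeed, the two stopping points would be at distance at least $2(r-r/\lambda)\ge r$, whereas \eqref{eq:box} bounds their distance by $A(2r/\lambda+2\theta+1)<r$. Choose a direction with no fall. If there is a rise to $z_1$, then from $z_1$ there is a fall in the backward direction, and hence none in the forward direction. Repeating this, we reach an endpoint after at most $\log D/\log\lambda$ rises. Thus $\pi(z)$ is within $\delta\log D+\theta$ of $\pi(x)$ or $\pi(y)$.

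Now pick $z\in[x,y]$ with $|\pi(z)-n|\le A$. If $K>\theta+A$, the above shows that $\hgt(z)<r_1$. Then \eqref{eq:box} gives $d(z,\gamma(n))\le A(r_1+2A+1)$, and we take $K$ larger than this number.
\end{proof}

\begin{lem}\label{lem:escape}
Let $b,c,\delta>0$ and let $j_0$ be a sufficiently large integer. If $d(z_j,z_{j+1})\le b$ for all $j\ge0$ and $\hgt(z_j)\ge cj$ for all $j\ge j_0$, then
\[
|\pi(z_j)-\pi(z_0)|\le Abj_0+\delta\log j+\theta\qquad(j\ge1).
\]
\end{lem}

\begin{proof}
Fix an integer $\lambda\ge2$ with $\theta/\log\lambda\le\delta$. For $j_0\le t\le t'\le\lambda t$, the points $z_t$ and $z_{t'}$ are joined by a path of length at most $b\lambda t$ and height at least $ct-b\ge ct/2$. Hence $|\pi(z_t)-\pi(z_{t'})|\le\theta$ by (S). We apply this on the intervals $[\lambda^ij_0,\lambda^{i+1}j_0]$, and use \eqref{eq:lip} before time $j_0$.
\end{proof}

\subsection{Chains}\label{sec:chains}

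Let $B_0,\ldots,B_k$ be a chain in $G$, and note that $k\ge1$. We measure length in $B_i$ with respect to a fixed free basis. Choose finite symmetric subsets $\A_i$ of the centralizer of $B_i$ whose union generates $G$, and such that $\A_i$ contains the basis of $B_j$ whenever $j$ is adjacent to $i$ in the commutation graph. Fix a subgroup $P$ containing $B_0$ and an integer $M\ge2$, and put $\kappa:=2M$.

\begin{definition}
A \emph{stack of height $m\ge0$} for $x\in G$ is an expression
\[
x=p\,w_1\cdots w_m,
\]
where $p\in P$, the sequence $i_1,\ldots,i_m$ is a walk in the commutation graph starting at $i_1=0$, and $w_j$ is a possibly empty word in $\A_{i_j}$. Its \emph{cost} is $\sum_j\kappa^j|w_j|$. We denote by $V(x)$ the least cost of a stack for $x$.
\end{definition}

Every element has a stack, since the commutation graph is connected. The function $V$ is invariant under left multiplication by $P$ and vanishes exactly on $P$. For $x\notin P$, choose a stack of least cost whose last word is nonempty, using the same walk and the same words for all elements of $Px$. Let $m(x)$ be its height, let $i(x)$ be the last vertex of the walk, and let $s(x)\in\A_{i(x)}$ be its last letter. Then
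\begin{equation}\label{eq:height}
\kappa^{m(x)}\le V(x)\qquad(x\notin P).
\end{equation}
For $x\in P$ we set $m(x)=0$.

\begin{lem}\label{lem:stack}
Let $x\in G$ and $m=m(x)$.
\begin{enumerate}
\item If $x\notin P$ and $b\in B_{i(x)}$ has length $M$, then $V(x\,s(x)^{-1}b)\le V(x)-\kappa^m/2$.
\item If $g$ is a product of $q$ words of total length $\ell$, each in one of the alphabets $\A_i$, then $V(xg)\le V(x)+\ell\kappa^{m+qk+1}$.
\end{enumerate}
\end{lem}

\begin{proof}
Deleting the last letter of $w_m$ lowers the cost by $\kappa^m$. The element $b$ commutes with the remaining letters of $w_m$, so we can move it past them. If $m\ge2$, it is a word of length $M$ in $\A_{i_{m-1}}$, and appending it to $w_{m-1}$ costs $M\kappa^{m-1}=\kappa^m/2$. If $m=1$, it lies in $B_0\le P$ and is absorbed into $p$ at no cost. This proves (1).

For (2), we append the $q$ words to the stack one at a time. Before each of them we extend the walk by at most $k$ steps, carrying empty words, to reach the required alphabet. When $m=0$, one more level is needed to start the walk.
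\end{proof}

Part (1) is the point of the definition: the cost can be lowered in exponentially many ways as a function of $M$, while $\kappa$ is only linear in $M$.

\subsection{Convention}
The simple random walk on a graph chooses one of the edge-ends at its current vertex uniformly and crosses that edge. A loop contributes two ends. A connected bounded degree graph quasi-isometric to a non-amenable group has positive Cheeger constant, and so
\begin{equation}\label{eq:gap}
\Prob_x(Z_n=y)\le C\rho^n\qquad\text{for all }x,y,n
\end{equation}
with some $\rho<1$; see \cite[Sections 4 and 10]{Woess}. In particular, the walk is transient.

\section{Alignment at logarithmic scale}\label{sec:alignment}

In this section we prove Theorem \ref{thm:positive}. To treat both of its cases at once, let $(w_n)$ be a Markov chain on a countable set $W$, let $\Phi:W\to G$ be a map, and put $Z_n=\Phi(w_n)$. We assume that there are an integer $b\ge1$ and $\rho<1$ such that, for each starting state $w$:
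\begin{enumerate}[label=(T\arabic*)]
\item $d(Z_n,Z_{n+1})\le b$ for all $n$;
\item $\Prob_w(Z_n=g)\le b\rho^n$ for all $n$ and $g$;
\item if $\ell\ge1$ and $d(\Phi(w),g)\le\ell$, then with probability at least $e^{-b\ell}$ the process $(Z_n)$ visits $\Ball(g,b)$ by time $b\ell$.
\end{enumerate}
These hold for a tame chain, with $\Phi$ the identity. They also hold for the simple random walk on a bounded degree graph with a quasi-isometry $\Phi$ to $G$. In that case (T2) follows from \eqref{eq:gap}, since the fibres of $\Phi$ have bounded size, and (T3) is obtained by following a shortest path.

Let $\epsilon=(\log2)/(bA)$, $\delta=\epsilon/100$ and $L_k=\lfloor\epsilon k\rfloor$. Let $K$ be given by Lemma \ref{lem:landing} for this $\delta$.

\begin{prop}\label{prop:align}
Let $k_0$ be sufficiently large, and suppose that $d(\Phi(w),\gamma(L_{k_0}))\le b$. Then, with $\Prob_w$--probability at least $2/3$, for all $n$ every geodesic from $id$ to $Z_n$ meets $\Ball(\gamma(\lfloor L_{k_0}/2\rfloor),K)$.
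\end{prop}

\begin{proof}
For each $k\ge k_0$ we look for a stopping time $t_k$ and a line $\gamma_k$ with coordinate $\pi_k$, determined by the path up to time $t_k$, such that
\begin{equation}\label{eq:pivot}
\pi_k(id)\le A\qquad\text{and}\qquad d(Z_{t_k},\gamma_k(L_k))\le b.
\end{equation}
We take $t_{k_0}=0$ and $\gamma_{k_0}=\gamma$.

For $k>k_0$, the interval $[4^k,2\cdot4^k]$ contains $\lfloor4^k/k\rfloor$ consecutive blocks of length $k\ge bAL_k$. At the first time $s$ of a block, choose one of the two lines $n\mapsto Z_s\gamma(\pm n)$ on which $id$ has non-positive coordinate, and call it $\gamma'$. By (T3), given the past, the walk visits $\Ball(\gamma'(L_k),b)$ during the block with probability at least $e^{-bAL_k}\ge2^{-k}$. The first success defines $t_k$ and $\gamma_k$. The probability that there is no success is at most $\exp(-2^{-k}\lfloor4^k/k\rfloor)$.

Next, fix $c>0$ with $(\#S+1)^c\rho<1$ and let $j_k=\lfloor L_k/(8Ab)\rfloor$. By \eqref{eq:lip}, only $O(j)$ points of $\gamma_k$ lie within distance $(b+c)j$ of $Z_{t_k}$. By (T1), (T2) and the strong Markov property, the event $d(Z_{t_k+j},\gamma_k)<cj$ has conditional probability $O\big(j(\#S+1)^{cj}\rho^j\big)$. Hence
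\begin{equation}\label{eq:away}
d(Z_{t_k+j},\gamma_k)\ge cj\qquad\text{for all }j\ge j_k,
\end{equation}
outside an event whose probability is exponentially small in $k$. Both failure probabilities are summable. So for large $k_0$, with probability at least $2/3$, all the $t_k$ are defined and \eqref{eq:away} holds for all $k\ge k_0$. We work on this event, and take $k_0$ large enough for the estimates below.

For $t_k\le n\le t_{k+1}$, Lemma \ref{lem:escape} and \eqref{eq:pivot} give
\[
\pi_k(Z_n)\ge L_k-A-Ab-\tfrac18L_k-\delta\log4^{k+2}-\theta\ge\tfrac34L_k+\theta.
\]
Let $\Ball_k:=\Ball(\gamma_k(\lfloor L_k/2\rfloor),K)$. Every $z\in\Ball_{k+1}$ is within distance $O(k)$ of $Z_{t_{k+1}}$, whose distance from $\gamma_k$ is at least $2c\cdot4^k$ by \eqref{eq:away}. Thus (S) gives $\pi_k(z)\ge\frac34L_k$.

Now let $z$ be either a point of $\Ball_{k+1}$ or a point $Z_n$ with $t_k\le n\le t_{k+1}$. Both $d(id,z)$ and $d(id,\gamma_k)$ are at most $5^k$. Since $\pi_k(id)\le A$ and $\pi_k(z)\ge\frac34L_k$, Lemma \ref{lem:landing} with $D=2\cdot5^k$ shows that every geodesic from $id$ to $z$ meets $\Ball_k$.

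Consequently, a geodesic from $id$ to $Z_n$ meets some $\Ball_k$. If $k>k_0$, its initial segment up to $\Ball_k$ meets $\Ball_{k-1}$. By downward induction, it meets $\Ball_{k_0}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $k_0$ be large, let $L=L_{k_0}$, and let $\Ball^\pm=\Ball(\gamma(\pm\lfloor L/2\rfloor),K)$. No geodesic issuing from $id$ meets both balls. Indeed, its segment between them would have height $O(L)$ and would meet $\Ball(id,K)$ by Lemma \ref{lem:landing}, although both balls are farther than $K$ from $id$.

Let $u(w)$ be the $\Prob_w$--probability that, for all sufficiently large $n$, every geodesic from $id$ to $Z_n$ meets $\Ball^+$. This event is shift invariant, so $u$ is bounded and harmonic. By (T3) there are states $w^\pm$ with $d(\Phi(w^\pm),\gamma(\pm L))\le b$. Proposition \ref{prop:align}, applied to $\gamma$ and to its reverse, gives $u(w^+)\ge2/3$ and $u(w^-)\le1/3$.
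\end{proof}

\section{Trapping the walk}\label{sec:trap}

We now turn to groups with a chain. The invariance under $H$ in the next statement will be needed in Section \ref{sec:erase}.

\begin{prop}\label{prop:trap}
Let $B_0,\ldots,B_k$ be a chain in $G$, and let $H\le P\le G$ with $B_0\le P$. Suppose that no nontrivial element of any $B_i$ is conjugate into $H$. Then $G$ has a model $\Lambda$, invariant under left multiplication by $H$, whose simple random walk almost surely reaches $P$ from every vertex and satisfies
\[
\sup_{p\in P}\E_p[\tau^2]<\infty,\qquad\text{where }\tau:=\min\{n\ge1:Z_n\in P\}.
\]
\end{prop}

\subsection{Combinatorial construction}

We use the notation of Section \ref{sec:chains}, with $M$ to be chosen later. By assumption, $B_i$ acts freely on $H\backslash G$ by right multiplication. Choose a point $z_0$ in each orbit. For $z=z_0g$ with $g\in B_i$, let $D_i(z)$ be a set of $3^M$ elements $b\in B_i$ of length $M$ such that the product $gb$ has no cancellation. Since $b$ consists of the last $M$ letters of $gb$,
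\begin{equation}\label{eq:inj}
\text{the map }(z,b)\mapsto zb\text{ is injective on }\{(z,b):z\in H\backslash G,\ b\in D_i(z)\}.
\end{equation}
The graph $\Lambda$ is obtained from the Cayley graph by adding, for each $x\notin P$, an edge
\[
\text{from}\quad x\quad\text{to}\quad x\,s(x)^{-1}b\qquad\text{for each }b\in D_{i(x)}\big(Hx\,s(x)^{-1}\big).
\]
We call the initial ends of these edges \emph{descending}. The orientation serves only to name them, and the walk crosses edges in both directions. As $i(x)$ and $s(x)$ depend only on $Px$, the graph is $H$--invariant.

\begin{lem}\label{lem:ends}
There is a constant $a$, independent of $M$, such that each vertex $x$ has at most $a$ ends that are not descending, and crossing any of them increases $V$ by at most $\kappa^{m(x)+a}$.
\end{lem}

\begin{proof}
Suppose that an added edge runs from $y$ to $x=ys^{-1}b$, where $i(y)=i$ and $s(y)=s$. By \eqref{eq:inj}, the coset $Hx$ and the index $i$ determine $b$, and then $s$ determines $y=xb^{-1}s$. So at most $\sum_i\#\A_i$ added edges terminate at $x$. The remaining non-descending ends belong to the Cayley graph.

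The element $b^{-1}s$ is a product of two words of total length $M+1\le\kappa$, because $b$ is a word in $\A_j$ for any $j$ adjacent to $i$. Each element of $S$ is a product of a fixed number of letters from $\bigcup_i\A_i$. The bound on $V$ now follows from Lemma \ref{lem:stack}(2).
\end{proof}

In particular, $\Lambda$ is a model of $G$.

\subsection{Random walks}

\begin{lem}\label{lem:drift}
If $M$ is sufficiently large, then for every $x\notin P$,
\[
\E_x[V(Z_1)]\le V(x)-1\qquad\text{and}\qquad\E_x[V(Z_1)^2]\le V(x)^2-V(x).
\]
\end{lem}

\begin{proof}
Let $m=m(x)$. Set $\xi=-1/2$ if the first step uses a descending end, and $\xi=\kappa^a$ otherwise. By Lemmas \ref{lem:stack}(1) and \ref{lem:ends},
\[
0\le V(Z_1)\le V(x)+\kappa^m\xi.
\]
The second case has probability at most $a3^{-M}$, while $\kappa=2M$. Hence for large $M$, uniformly in $x$, we have $\E[\xi]\le-2/5$ and $\E[\xi^2]\le3/10$. The first inequality follows since $\kappa^m\ge4$. Using \eqref{eq:height}, we also get
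\[
\E_x[V(Z_1)^2]\le V(x)^2-\tfrac45\kappa^mV(x)+\tfrac3{10}\kappa^{2m}\le V(x)^2-\tfrac12\kappa^mV(x).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trap}]
Fix $M$ as in Lemma \ref{lem:drift}, and let $T=\min\{n\ge0:Z_n\in P\}$. Summing the two drift inequalities up to time $T$ gives
\[
\E_x[T]\le V(x)\qquad\text{and}\qquad\E_x\Big[\sum_{n<T}V(Z_n)\Big]\le V(x)^2.
\]
By the Markov property,
\[
\E_x[T^2]\le2\,\E_x\Big[\sum_{n<T}(T-n)\Big]=2\,\E_x\Big[\sum_{n<T}\E_{Z_n}[T]\Big]\le2V(x)^2.
\]
A vertex of $P$ has no descending ends, so its neighbors satisfy $V\le\kappa^a$. The bound on $\E_p[\tau^2]$ follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trap}]
Apply the construction with $P=B_0$ and $H=\{id\}$. The walk returns to $B_0$ infinitely often by Proposition \ref{prop:trap}. For $p\in P$ and $j\ge1$, Lemma \ref{lem:drift} gives $\E_p[V(Z_{j\wedge\tau})^2]\le\kappa^{2a}$. Decomposing at the last visit to $P$ before time $n$, we obtain for $t\ge1$
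\begin{equation}\label{eq:tight}
\Prob(V(Z_n)\ge t)\le\sum_{j\ge1}\sup_{p\in P}\Prob_p\big(\tau>j,\ V(Z_j)\ge t\big)\le C\sum_{j\ge1}\min(j^{-2},t^{-2})\le\frac{C'}{t}.
\end{equation}

Suppose that $G$ acts acylindrically on a hyperbolic space $X$. A loxodromic element has virtually cyclic centralizer, and a subgroup with no loxodromic element has bounded orbits \cite[Theorem 1.1 and Corollary 6.9]{Osin}. Since $\langle\A_i\rangle$ commutes with $B_i$, it has bounded orbits. The group $B_0$ lies in one of these subgroups. So there is $D>0$ with
\[
d_X(o,xo)\le D\,(m(x)+1)\qquad\text{for all }x\in G.
\]
By \eqref{eq:height}, if $d_X(o,xo)\ge R>D$ then $V(x)\ge\kappa^{R/D-1}$. We conclude by \eqref{eq:tight}.
\end{proof}

\section{Erasing the past}\label{sec:erase}

\begin{definition}\label{dfn:independent}
Two chains $(B_i)$ and $(B_j')$ in $G$ are \emph{independent} if
\begin{enumerate}
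\item no nontrivial element of any $B_i$ is conjugate to an element of any $B'_j$, and
\item $B_0$ and $B_0'$ commute, and $B_0\times B_0'$ is undistorted in $G$.
\end{enumerate}
\end{definition}

\begin{thm}\label{thm:general}
A finitely generated group with two independent chains has a Liouville model.
\end{thm}

Together with Proposition \ref{prop:examples}, this proves Theorem \ref{thm:main}. Put $H_1=B_0$, $H_2=B_0'$ and $P=H_1\times H_2$. We will build a model $\Gamma_1$ on which the walk stays near $P$, erasing its first coordinate while it lengthens the second, and a model $\Gamma_2$ on which it does the opposite. We then alternate between them.

\subsection{Two models}

On a free group with basis $\alpha,\beta$, let $\phi$ be the map that fixes $id$ and deletes the last letter of any other reduced word, with the exceptions
\[
\phi(\alpha^{-1})=\alpha,\quad\phi(\beta^{-1})=\beta,\quad\phi(\alpha^n\beta)=\alpha^{n+1},\quad\phi(\beta^n\alpha)=\beta^{n+1}\qquad(n\ge1).
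\]
The exceptions ensure that every element, including $id$, has exactly three preimages. The map $\phi$ moves each point by at most $2$. Let $\|x\|$ be the least $n$ with $\phi^n(x)=id$; it lies between $|x|$ and $|x|+1$. We use this notation in both $H_1$ and $H_2$.

Proposition \ref{prop:trap}, applied to the chain $(B_j')$ and to $H_1\le P$, gives an $H_1$--invariant model $\Lambda_1$. For an integer $J$, let $\Gamma_1$ be obtained from $\Lambda_1$ by adding $J$ edges between $(x,\phi^2y)$ and $(\phi x,y)$, for each $(x,y)\in P$. At a vertex $(x,y)\in P$ this adds
\begin{itemize}
\item $9J$ \emph{forward} ends, leading to the points $(\phi x,y')$ with $\phi^2y'=y$, and
\item $3J$ \emph{backward} ends, leading to the points $(x',\phi^2y)$ with $\phi x'=x$.
\end{itemize}
We define $\Lambda_2$ and $\Gamma_2$ by exchanging the two chains and the two coordinates. All statements about $\Gamma_1$ below have symmetric versions for $\Gamma_2$, and we choose the constants to work for both.

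Since $P$ is undistorted, there is an integer $C_1$ such that
\[
\big|\|x\|-\|x'\|\big|+\big|\|y\|-\|y'\|\big|\le C_1\,d\big((x,y),(x',y')\big).
\]
Set $\psi(x,y)=\|x\|+\|y\|$ on $P$, and extend it to $G$ by $\psi(g)=\min_{p\in P}(\psi(p)+C_1d(p,g))$. This function takes non-negative integer values, is $C_1$--Lipschitz, and has finite sublevel sets. Let $Q$ be $C_1$ times the largest $d$--length of an edge of $\Gamma_1$ or $\Gamma_2$. It does not depend on $J$.

Consider the walk on $\Gamma_1$ started in $P$. Let $0=\sigma_0<\sigma_1<\cdots$ be the times of its visits to $P$, and write $Z_{\sigma_k}=(X_k,Y_k)$ and $\tau_k=\sigma_{k+1}-\sigma_k$. Let $\E_k$ denote expectation given the past at time $\sigma_k$.

\begin{lem}\label{lem:induced}
For sufficiently large $J$, there is a constant $C_2\ge1$ such that
\[
\E_k[\tau_k^2]\le C_2,\qquad\E_k[\psi(Z_{\sigma_{k+1}})]\ge\psi(Z_{\sigma_k})+\tfrac14,\qquad\E_k\|X_{k+1}\|^2\le\|X_k\|^2-\tfrac12\|X_k\|+C_2.
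\]
\end{lem}

\begin{proof}
Suppose first that the walk leaves $(x,y)$ by a forward or backward end. Then $\tau_k=1$. The expected change of $\|x\|$ is $(3-9)/12=-1/2$ if $x\ne id$, and is non-negative if $x=id$. The expected change of $\|y\|$ is at least $(18-6)/12=1$ if $y\ne id$, and is $14/12$ if $y=id$. So the expected change of $\psi$ is at least $1/2$.

Otherwise the walk performs an excursion of the walk on $\Lambda_1$, since the two graphs agree at vertices outside $P$. This case has probability $O(1/J)$. Conditioned on it, $\tau_k$ has second moment bounded independently of $J$, by Proposition \ref{prop:trap}. In both cases $\|x\|$ and $\psi$ change by at most $Q\tau_k$.

This gives the first inequality. For large $J$ it gives the second, and shows that the expected change of $\|x\|$ is at most $-1/4$ when $x\ne id$. Expanding the square gives the third.
\end{proof}

We fix such a $J$ from now on.

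\subsection{Coupling and escape}

\begin{lem}\label{lem:couple}
Walks on $\Gamma_1$ started at $(x,y)$ and $(x',y)$ can be coupled so that they almost surely meet.
\end{lem}

\begin{proof}
We keep the two walks in the same $H_1$--orbit, so that they visit $P$ at the same times. We match the ends belonging to $\Lambda_1$ by the element of $H_1$ that carries one position to the other. At points of $P$, we match forward ends that lead to the same second coordinate, and match backward ends with backward ends arbitrarily. This is a bijection between the ends at the two positions, and matched ends lead to points in the same $H_1$--orbit.

By Lemma \ref{lem:induced}, there is an integer $C_3$ such that $\|X_k\|^2+\|X_k'\|^2$ has expected change at most $-1$ whenever $\|X_k\|+\|X_k'\|>C_3$. Hence, almost surely, $\|X_k\|+\|X_k'\|\le C_3$ for infinitely many $k$. Each time this happens, the next $C_3$ steps are all forward with probability bounded below. In that case both first coordinates become $id$ and the walks meet.
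\end{proof}

\begin{lem}\label{lem:noreturn}
If $D$ is sufficiently large, then for every $p\in P$ the walk on $\Gamma_1$ satisfies
\[
\Prob_p\big(\psi(Z_n)>\psi(p)-D\text{ for all }n\big)\ge0.9.
\]
\end{lem}

\begin{proof}
By Lemma \ref{lem:induced}, we have $\psi(Z_{\sigma_k})\ge\psi(p)+k/4+N_k$ for a martingale $(N_k)$ with $N_0=0$ and $\E[N_k^2]\le C_2Q^2k$. Between $\sigma_k$ and $\sigma_{k+1}$, the value of $\psi$ drops by at most $Q\tau_k$. So it suffices that $|N_k|$ and $Q\tau_k$ are both less than $k/8+D/2$ for all $k$. By Doob's inequality on dyadic blocks and Chebyshev's inequality, this fails with probability at most
\[
\sum_{j\ge0}\frac{C_2Q^22^{j+1}}{(2^j/8+D/2)^2}+\sum_{k\ge0}\frac{C_2Q^2}{(k/8+D/2)^2},
\]
which tends to $0$ as $D\to\infty$.
\end{proof}

Given an integer $D$, we say that an integer $R$ is \emph{good} for a path if the path visits
\[
E_R:=\{(x,y)\in P:\|x\|\le D,\ R-D\le\psi(x,y)\le R\}
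\]
before $\psi$ first exceeds $R$. Otherwise $R$ is \emph{bad}.

\begin{lem}\label{lem:arrive}
The following holds for all sufficiently large $D$. Let $\Gamma^*$ be any model that agrees with $\Gamma_1$ at all vertices outside a finite set, and let $z,z'\in G$. Then there are arbitrarily large $R$ such that, for the walk on $\Gamma^*$ from each of $z$ and $z'$, the integer $R$ is good with probability at least $1/2$.
\end{lem}

\begin{proof}
First consider the walk on $\Gamma_1$ from $p\in P$, and let $N$ be large. The martingale bound in the previous proof shows that $\psi(Z_{\sigma_{5N}})>N$ with probability tending to $1$. On this event, for each $R\in[\psi(p),N]$, the first time at which $\psi$ exceeds $R$ lies in $(\sigma_k,\sigma_{k+1}]$ for some $k<5N$. Then
\[
R-Q\tau_k<\psi(Z_{\sigma_k})\le R.
\]
Thus each $k$ arises from at most $Q\tau_k$ values of $R$, and these values are good unless $Q\tau_k>D$ or $\|X_k\|>D$. By Lemma \ref{lem:induced},
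\[
\E\big[\tau_k1_{\{Q\tau_k>D\}}\big]\le\frac{C_2Q}{D},\qquad\E\big[\tau_k1_{\{\|X_k\|>D\}}\big]\le\frac{C_2\,\E\|X_k\|}{D},
\]
and summing its third inequality gives $\sum_{k<5N}\E\|X_k\|\le2\|X_0\|^2+10C_2N$. Therefore
\begin{equation}\label{eq:cesaro}
\limsup_{N\to\infty}\frac1N\sum_{R=1}^N\Prob_p(R\text{ is bad})\le\frac{5C_2Q^2+10C_2^2Q}{D}.
\end{equation}
We take $D$ so large that the right side is at most $0.1$.

Now consider the walk on $\Gamma^*$ from $z$. By transience, there is a time $t$ from which on it avoids the finite exceptional set, with probability at least $0.9$. On this event it coincides with a walk that follows $\Gamma^*$ until time $t$ and $\Gamma_1$ afterwards. The latter walk reaches $P$ at an almost surely finite time after $t$, and its path up to then affects only finitely many $R$. By the strong Markov property and Fatou's lemma, the left side of \eqref{eq:cesaro} is at most $0.2$ for the walk on $\Gamma^*$ from $z$. The same holds for $z'$. Hence the two probabilities that $R$ is bad add up to less than $1/2$ for infinitely many $R$.
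\end{proof}

\subsection{Alternating the models}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Fix $D$ as in Lemmas \ref{lem:noreturn} and \ref{lem:arrive}. Define the \emph{level} of an edge to be the larger value of $\psi$ at its endpoints. Given integers $-1=R_0<R_1<\cdots$, let $\Gamma$ be the graph whose edges with level in $(R_{j-1},R_j]$ are those of $\Gamma_1$ for odd $j$ and those of $\Gamma_2$ for even $j$. This is a model of $G$, and its degrees are bounded by a number $\Delta$ that does not depend on the sequence. At vertices with $R_{j-1}<\psi\le R_j-Q$, it agrees with $\Gamma_1$ or $\Gamma_2$ according to the parity of $j$.

Enumerate the pairs of elements of $G$ as $(z_l,z_l')$, $l\ge1$. Suppose that $R_0,\ldots,R_{2l-2}$ have been chosen, and let $\Gamma^*$ be the graph obtained by setting $R_{2l-1}=\infty$. Take $R>R_{2l-2}$ as in Lemma \ref{lem:arrive} for $\Gamma^*$, $z_l$ and $z_l'$, and put $R_{2l-1}:=R+Q$. Whatever the later choices are, $\Gamma$ agrees with $\Gamma^*$ at vertices with $\psi\le R$. So the walks on $\Gamma$ from $z_l$ and from $z_l'$ each visit $E_R$ with probability at least $1/2$.

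Consider the finite set
\[
W_l:=\{(id,y)\in P:\|y\|=R_{2l-1}+D\}.
\]
From $(x,y)\in E_R$ we can reach $W_l$ by deleting $x$ and taking at most $Q+3D$ successive $\phi$--preimages of $y$. Hence $d((x,y),W_l)\le\ell_0$ for a constant $\ell_0$ independent of $l$. As $\Gamma$ contains the Cayley graph,
\begin{equation}\label{eq:hit}
\text{the walks from $z_l$ and $z_l'$ each visit $W_l$ with probability at least }c:=\tfrac12\Delta^{-\ell_0}.
\end{equation}

Any two points $q,q'\in W_l$ have the same first coordinate. By Lemmas \ref{lem:couple} and \ref{lem:noreturn} for $\Gamma_2$, the walks on $\Gamma_2$ from $q$ and $q'$ can be coupled so that, with probability at least $0.8$, they meet without leaving $\{\psi>R_{2l-1}\}$. Since $W_l$ is finite, we can choose $R_{2l}$ so large that for all $q,q'\in W_l$, with probability at least $1/2$, they meet without leaving $\{R_{2l-1}<\psi\le R_{2l}-Q\}$. In this region $\Gamma$ agrees with $\Gamma_2$, so
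\begin{equation}\label{eq:meet}
\text{the walks on $\Gamma$ from $q$ and $q'$ can be coupled to meet with probability at least }\tfrac12.
\end{equation}
This completes the construction of $\Gamma$.

Suppose that $u$ is a non-constant bounded harmonic function on $\Gamma$, normalized so that $\inf u=0$ and $\sup u=1$. By \eqref{eq:meet}, we have $\max_{W_l}u-\min_{W_l}u\le1/2$. By \eqref{eq:hit} and optional stopping,
\[
u(z_l)\ge c\min_{W_l}u\qquad\text{and}\qquad1-u(z_l')\ge c\big(1-\max_{W_l}u\big).
\]
Adding these gives $u(z_l')-u(z_l)\le1-c/2$ for every $l$. The supremum of the left side over all $l$ is $1$, which is a contradiction.
\end{proof}

\appendix
\section{Groups with independent chains}\label{app:examples}

By a Schottky group we mean a convex cocompact free subgroup of $\SL_2(\Z)$ of rank two. Its nontrivial elements are hyperbolic. Its orbit map to $\mathbb{H}^2$ is a quasi-isometric embedding, so the logarithm of the matrix norm grows linearly with word length.

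\begin{lem}\label{lem:schottky}
There are Schottky groups $U,U'\le\SL_2(\Z)$ such that no nontrivial element of $U$ is conjugate in $\GL_2(\Z)$ to an element of $U'$.
\end{lem}

\begin{proof}
Let $U$ be any Schottky group. The axes of its nontrivial elements project into a compact subset $\Omega$ of the non-compact orbifold $\GL_2(\Z)\backslash\mathbb{H}^2$. As closed geodesics are dense, there are hyperbolic elements $g,h\in\SL_2(\Z)$ with no common fixed point whose axes both project to curves that leave the $2$--neighborhood of $\Omega$. For large $N$, the group $U'=\langle g^N,h^N\rangle$ is Schottky. The axis of each of its nontrivial elements follows a translate of the axis of $g$ or $h$ for a time that tends to infinity with $N$. So for large $N$ it stays within distance $1$ of that translate for a full period, and its projection leaves $\Omega$.
\end{proof}

\begin{prop}\label{prop:examples}
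Each group in Theorem \ref{thm:main} has two independent chains.
\end{prop}

\begin{proof}
For $F_4\times F_4$, write $F_4=F*F'$ with $F$ and $F'$ of rank two. The chains $(F\times1,\,1\times F)$ and $(1\times F',\,F'\times1)$ are independent, the subgroup $F\times F'$ being a retract.

In the other cases there is a natural homomorphism $\varrho:G\to\GL_n(\Z)$, given by the inclusion or by the action on first homology (with $n=2g$ for $\Mod(\Sigma_g)$). We first find subgroups $G_0,\ldots,G_k$ whose commutation graph is connected, whose centralizers generate $G$, and such that each $\varrho(G_i)$ contains the copy of $\SL_2(\Z)$ acting on some pair of coordinates.
\begin{itemize}
\item In $\Mod(\Sigma_g)$, take the subgroups supported on the $g$ standard disjoint one-holed tori. They commute pairwise. Each of Lickorish's $3g-1$ curves, whose Dehn twists generate $\Mod(\Sigma_g)$ \cite[Chapter 4]{FM}, meets at most two of these tori. Since $g\ge3$, its twist centralizes one of the subgroups.
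\item In $\SL_n(\Z)$ and $\Out(F_n)$, take for each pair of basis elements the subgroup given by the automorphisms that preserve the span of the pair and fix the other basis elements. These subgroups generate $G$, as they contain the elementary matrices or the Nielsen generators. Disjoint pairs give commuting subgroups, and the disjointness graph on pairs is connected when $n\ge5$.
\end{itemize}
We number them so that $G_0$ and $G_1$ commute and correspond to disjoint pairs of coordinates.

Lifting bases of the groups in Lemma \ref{lem:schottky}, we obtain free subgroups $U_i,U_i'\le G_i$ that $\varrho$ maps isomorphically to the copies of $U$ and $U'$ on the corresponding pair of coordinates. Then $(U_0,U_1,\ldots,U_k)$ and $(U_1',U_0',U_2',\ldots,U_k')$ are chains.

If $x$ is a nontrivial element of $U_i$ or $U_i'$, then the image of $\varrho(x)-I$ has finite index in the coordinate sublattice $\Z^2$ of that pair. So a conjugacy between two such elements carries one coordinate sublattice onto the other, and restricts to a conjugacy in $\GL_2(\Z)$. Lemma \ref{lem:schottky} now gives condition (1) of Definition \ref{dfn:independent}.

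Finally, let $x\in U_0$ and $y\in U_1'$. The logarithm of the norm of $\varrho(xy)$ is at least $c\max(|x|,|y|)-C$ and at most $C\,d(id,xy)$, for constants $c,C>0$. Hence $U_0\times U_1'$ is undistorted, which is condition (2).
\end{proof}

\end{document}
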